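\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathcal E}
\newcommand{\Conf}{\mathcal C}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\med}{\operatorname{med}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}
\title[Folded contours and the Mandelstam representation]{Feynman integrals, folded contours, and the Mandelstam representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Mandelstam analyticity for all four-point Feynman integrals with massless external particles, planar or not, to all loop orders. For the lightest particle of a massive theory we prove it outside three wedges around the cuts.
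\end{abstract}
\maketitle

\subsection{Physical background}
A two-to-two amplitude for particles of mass $M$ is a function of three invariants with $s+t+u=4M^2$. Mandelstam \cite{M1} proposed in 1958 that its only singularities on the physical sheet lie on three real cuts, one in each variable. This fails for heavy external particles, because of anomalous thresholds. It is still expected for the lightest particle of a theory, and is then known as \emph{maximal analyticity}. The numerical S-matrix bootstrap builds it into its ansatz, for massive particles \cite{KPR} and for massless ones such as the photon \cite{HHKMP}.

The difficulty is visible in the box graph. For $M=0$, the denominator of its parametric integrand is
$$m^2(\alpha_1+\alpha_2+\alpha_3+\alpha_4)^2-s\,\alpha_1\alpha_3-t\,\alpha_2\alpha_4\ .$$
If $\Imag s$ and $\Imag t$ have opposite signs, this can vanish for positive $\alpha_e$, and the contour must be moved a finite distance. The box can be treated explicitly \cite{M2}. For a general graph there are complex Landau curves which nobody knows how to list, and one has to show that none of them is singular. A proof to all orders is recorded as an open problem in \cite[\S IV.A]{CSZ}, where the hypothesis is formulated for a theory with a mass gap.

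We solve the problem completely when the scattered particle is massless, and partially when it is massive.

\subsection{Statement of results}
Let $G$ be a connected graph with internal masses $m_e$, and four legs with incoming momenta $p_j$, where $p_j^2=M^2$. Put $s=(p_1+p_2)^2$, $t=(p_1+p_4)^2$ and $u=(p_1+p_3)^2$. In dimension $D$, with propagator exponents $\nu_e$, its Feynman integral is, up to a prefactor,
\begin{equation}\label{IG}
I_G=\int_{\alpha_e>0}\frac{e^{Q-K}}{\Psi_G^{D/2}}\prod_e\alpha_e^{\nu_e-1}d\alpha_e\ ,
\qquad Q=\frac{\Phi_G}{\Psi_G}\ ,\quad K=\sum_e m_e^2\alpha_e\ .
\end{equation}
Here $\Psi_G,\Phi_G$ are the Symanzik polynomials. We regard $I_G$ as a meromorphic function of $(D,\nu)$. Its poles lie on hyperplanes which do not depend on $s,t$, and our statements apply to all its Laurent coefficients.

Let $s_0$ be the least value of $(\sum m_e)^2$ over the edge cuts separating legs $1,2$ from legs $3,4$. If there is no such cut, $s_0$ may be any positive number. Define $t_0,u_0$ similarly.

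\begin{thm}\label{thmA}
Let $M=0$ and all $m_e>0$. For every graph $G$, the integral $I_G$ extends holomorphically from a neighbourhood of $s=t=0$ to
$$\Omega=\{(s,t)\in\C^2:\ s\notin[s_0,\infty),\ t\notin[t_0,\infty),\ u\notin[u_0,\infty)\}\ .$$
It grows at most polynomially at infinity and near the cuts, and satisfies Mandelstam's double dispersion relation $(\ref{Mandelstam})$ with finitely many subtractions.
\end{thm}

A massless particle also propagates in loops, so we must allow $m_e=0$. The integral then needs an infra-red regularisation, which is defined in \S\ref{sectMassless}.

\begin{thm}\label{thmB}
Let $M=0$ and $m_e\geq0$. For every graph $G$, the regularised integral $I_G$ is holomorphic on
$$\Omega_0=\{(s,t)\in\C^2:\ s,t,u\notin[0,\infty)\}\ .$$
\end{thm}

This covers, for instance, all the integrals of light-by-light scattering and of four-gluon scattering. For massive external particles, write
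\begin{equation}\label{STU}
S=s-\tfrac43M^2\ ,\qquad T=t-\tfrac43M^2\ ,\qquad U=u-\tfrac43M^2\ .
\end{equation}

\begin{thm}\label{thmC}
Let $G$ be one-particle irreducible, with $m=\min_e m_e>0$. Suppose that $\lambda=\sqrt{5/12}\,M/m$ is less than $1$. Then $I_G$ extends holomorphically from a neighbourhood of $S=T=0$ to the cone $\Omega_\lambda$ where $S,T,U$ are non-zero and
$$|\arg S|,\ |\arg T|,\ |\arg U|\ >\ \arcsin\lambda\ .$$
\end{thm}

For the lightest particle we have $M\leq m$, so the excluded wedges have half-angle less than $41^\circ$. Three non-zero complex numbers always leave an angular gap of at least $120^\circ$. Hence every complex ratio $S:T:U$ with non-zero terms occurs in $\Omega_\lambda$, on an unbounded sector of energies. We do not prove analyticity inside the wedges, and so the massive conjecture of \cite{CSZ} remains open there.

\subsection{Folded contours}
We integrate over the positions of the vertices, where planarity plays no role. The external momenta span a copy of $\C^3$. A contour for the vertices must keep every squared distance off the negative axis, and it must keep the four plane waves bounded.

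Inside $\C^3$ there is a real four-dimensional subspace in which the forbidden differences lie in two opposite convex cones. The first requirement then becomes a Lipschitz inequality for a height function on $\R^3$. This inequality survives taking maxima and minima, so the contour can be folded. We place the folds according to the positions of the four external vertices, and rotate one slab between them. This meets the second requirement.

The resulting contour contains null separations. Flattening it by an amount $\varepsilon$ makes the plane waves grow at a rate of order $\varepsilon$, but makes the propagators decay at a rate of order $m\sqrt\varepsilon$. For small $\varepsilon$ the integral converges absolutely.

\subsection{Contents}
In \S\ref{sectNetworks} we estimate graph Laplacians and remove ultraviolet divergences. In \S\ref{sectPosition} we write $I_G$ as a contour integral over vertex positions. The geometry of the folds is in \S\ref{sectHeights}, and it is applied in \S\ref{sectContinuation} to prove theorem \ref{thmC}. Theorems \ref{thmA} and \ref{thmB} are proved in \S\ref{sectDispersion} and \S\ref{sectMassless}. Some consequences and questions are collected in \S\ref{sectFinal}.

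\subsection{Relation to other work}
\begin{itemize}
\item \emph{All-order arguments.} Proofs of the representation were proposed by Eden \cite{E} and by Landshoff, Polkinghorne and Taylor \cite{LPT}. They overlook isolated real points of Landau curves, which the same authors then discovered \cite{ELPT}. Our proof does not use the Landau equations.
\item \emph{Real Schwinger parameters.} Wu \cite{Wu} proved analyticity on the triangle below the thresholds; see also \cite{Na}. The closest recent all-order result is due to Mizera \cite{Mi1}. He continues from this triangle along complexified real lines, and obtains crossing symmetry in a range of masses which includes that of theorem \ref{thmA}. Such lines do not reach high energy at a fixed non-real angle. For crossing in the planar limit see \cite{Mi2}.
\item \emph{Axiomatic results.} The domains of Bros, Epstein and Glaser \cite{BEG} and of Martin \cite{Ma} hold beyond perturbation theory. They require a mass gap, and are smaller than the Mandelstam domain.
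\item \emph{Techniques.} Placing all vertices on a totally real submanifold of complex space-time is in the spirit of Kontsevich and Segal \cite{KS}. Contours folded in time are familiar from the Schwinger--Keldysh formalism, and occur on the complex sphere in work of Bros and Viano \cite{BV}. For ultraviolet divergences we use the partial factorisation of graph polynomials, in the form given by Brown \cite{Br}, and Panzer's partial integration \cite{Pa}.
\end{itemize}

\section{Feynman integrals and graph Laplacians}\label{sectNetworks}
A self-edge contributes a constant factor, so we assume that there are none. Let the vertices be $v_0,\ldots,v_n$, with $n\geq1$, and let leg $j$ be attached to $v(j)$. Until \S\ref{sectMassless} we assume that $m=\min_e m_e>0$. We also assume either that $M=\lambda=0$, or that the hypotheses of theorem \ref{thmC} hold.

\subsection{Energies}
Let $\Lambda(\alpha)$ be the matrix of the quadratic form $\sum_e(\phi_{e^+}-\phi_{e^-})^2/\alpha_e$ on functions $\phi$ on the vertices which vanish at $v_0$. For vectors $k_1,\ldots,k_4$ with sum zero, put
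$$\EE(k)=\sum_{i,j}k_i\cdot k_j\,(\Lambda^{-1})_{v(i)v(j)}\ ,$$
where entries with an index $v_0$ are zero. The matrix-tree theorem gives
$$\Psi_G=\det\Lambda\,\prod_e\alpha_e\ ,\qquad Q=\EE(p)\ .$$
For positive $\alpha$, the entries of $\Lambda^{-1}$ are bounded by effective resistances, and so by $\sum_e\alpha_e$.

Assign to the legs $j=1,2,3,4$ the signs
$$(\sigma_j,\sigma'_j)=(+,+),\ (+,-),\ (-,+),\ (-,-)\ .$$
Then $4p_i\cdot p_j=\sigma_i\sigma_j\,s+\sigma'_i\sigma'_j\,u+\sigma_i\sigma'_i\sigma_j\sigma'_j\,t$. Give $\C^3$ its standard bilinear form, and for $P\in\C^3$ define
$$k_j(P)=\tfrac12(\sigma_jP_1,\ \sigma'_jP_2,\ -\sigma_j\sigma'_jP_3)\ ,\qquad
\mu_j=\tfrac1{\sqrt3}(\sigma_j,\ \sigma'_j,\ \sigma_j\sigma'_j)\ .$$
Comparing Gram matrices, we find that
\begin{equation}\label{split}
Q=\EE(k(P))+M^2\EE(\mu)\qquad\hbox{if }\ (P_1^2,P_2^2,P_3^2)=(S,U,T)\ .
\end{equation}
The first term is linear in $(S,U)$, and has real coefficients when $\alpha$ is real.

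\begin{lem}\label{lemLaplace}
Let $|\arg\alpha_e|\leq\theta<\pi/2$ and $\beta_e=|\alpha_e|>0$. Then
$$\cos^n\theta\,\det\Lambda(\beta)\leq|\det\Lambda(\alpha)|\leq\det\Lambda(\beta)\ ,
\qquad M^2\Real\EE(\mu)\leq\frac{\lambda^2m^2}{\cos\theta}\sum_e\beta_e\ .$$
\end{lem}
\begin{proof}
Write $\Lambda(\alpha)=\Lambda_1+i\Lambda_2$, so that $\Lambda_1\geq\cos\theta\,\Lambda(\beta)>0$. Simultaneous diagonalisation gives $|\det\Lambda(\alpha)|\geq\det\Lambda_1$ and $\Real\Lambda(\alpha)^{-1}\leq\Lambda_1^{-1}$. The upper bound on the determinant holds because it is a polynomial in the $1/\alpha_e$ with positive coefficients.

It remains to prove that $\EE(\mu)\leq\frac5{12}\sum\beta_e$ at $\alpha=\beta$, when $G$ has no bridge. By Thomson's principle, $\EE(\mu)\leq\sum\beta_e|f(e)|^2$ for any flow $f$ with sources $\mu_j$. Any two distinct vertices are joined by two edge-disjoint paths. So there is a unit flow $g_{ij}$ from $v(i)$ to $v(j)$ with $|g_{ij}|\leq\frac12$. Take $f=\frac14\sum_{i<j}g_{ij}(\mu_i-\mu_j)$.

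By convexity, $|f(e)|$ is bounded by its largest value when all $g_{ij}(e)=\pm\frac12$. In that case $f(e)=\frac18\sum n_i\mu_i$, where $n_i$ counts wins minus losses in a tournament of four players. Thus $\sum n_i=0$ and $\sum n_i^2\leq20$. Since $\mu_i^2=1$ and $\mu_i\cdot\mu_j=-\frac13$ for $i\neq j$, we get $|f(e)|^2\leq\frac1{64}\cdot\frac43\cdot20=\frac5{12}$.
\end{proof}

In particular, $\Real(Q-K)\leq-\frac12(1-\lambda^2)K$ for positive $\alpha$ and small $(S,U)$.

\subsection{Ultraviolet divergences}
For a non-empty set of edges $\gamma$ with loop number $h_\gamma$, put $\omega_\gamma=\sum_{e\in\gamma}\nu_e-Dh_\gamma/2$, and let $\omega=\omega_G$. The partial factorisations \cite[\S2.1]{Br} state that
\begin{equation}\label{factor}
\Psi_G=\Psi_\gamma\Psi_{G/\gamma}+R_1\ ,\qquad\Phi_G=\Psi_\gamma\Phi_{G/\gamma}+R_2\ .
\end{equation}
Here $\Psi_\gamma$ has degree $h_\gamma$, and every monomial of $R_1$ and $R_2$ has degree greater than $h_\gamma$ in the variables of $\gamma$. Call $(D,\nu)$ \emph{convergent} if $\Real\omega_\gamma>0$ for all $\gamma$. By power counting, $(\ref{IG})$ then converges absolutely for small $(S,U)$.

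\begin{lem}\label{lemUV}
Near any value of $(D,\nu)$, the meromorphic continuation of $I_G$ is a finite linear combination of convergent integrals $(\ref{IG})$ with shifted $D$ and $\nu$. The coefficients are polynomials in $s,t,D,\nu$ and the masses, divided by products of forms $\omega_\gamma+l$ with $l\in\mathbb Z$.
\end{lem}
\begin{proof}
We follow \cite{Pa}. Let $\partial=\sum_{e\in\gamma}\alpha_e\partial/\partial\alpha_e$, and put $\Psi'=(\partial-h_\gamma)\Psi_G$ and $\Phi'=(\partial-h_\gamma)\Phi_G$. In the convergent range, rescaling the variables of $\gamma$ shows that $\omega_\gamma I_G$ is the integral $(\ref{IG})$ with the extra factor
$$\frac D2\frac{\Psi'}{\Psi_G}+\sum_{e\in\gamma}m_e^2\alpha_e-\frac{\Phi'}{\Psi_G}+\frac{\Phi_G\Psi'}{\Psi_G^2}\ .$$
Expand the numerators in monomials. Each term is a shifted integral. By $(\ref{factor})$, the shift raises $\omega_\gamma$ by at least one and lowers no $\omega_{\gamma'}$. Finitely many such steps make all terms convergent.
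\end{proof}

It therefore suffices to prove theorems \ref{thmA} and \ref{thmC} for $(D,\nu)$ in a compact set of convergent values. We assume this until \S\ref{sectMassless}. All estimates will be uniform in $(D,\nu)$.

\subsection{Real scattering angles}
We shall always continue $I_G$ along rays from the origin. Say that a point $(S,U)$ is \emph{regular} if, for all nearby $(S',U')$, the germ $\rho\mapsto I_G(\rho S',\rho U')$ continues analytically along $0\leq\rho\leq1$, with a value at $\rho=1$ which is holomorphic in $(S',U')$. This defines a single-valued holomorphic function on the set of regular points.

\begin{lem}\label{lemReal}
If $(S,U)\in e^{i\psi}\R^2$ with $0<\psi<\pi$, then $(S,U)$ is regular.
\end{lem}
\begin{proof}
Multiply all $\alpha_e$ by $e^{i(\pi/2-\psi)}$. For small $(S,U)$ this does not change the integral. Along the given ray the first term of $(\ref{split})$ becomes imaginary, and the real part of the exponent is at most $-\sin\psi\,(1-\lambda^2)m^2\sum|\alpha_e|$. The rotated integral therefore converges in a neighbourhood of the ray.
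\end{proof}

The limit $\psi\to0$ is Feynman's prescription. So the radial continuation is the one on the physical sheet.

\section{Contours in position space}\label{sectPosition}
Fix angles $\vartheta$ and $\theta$ such that
\begin{equation}\label{angles}
0<\vartheta-\pi/2<\theta<\pi/2\ ,\qquad\cos\theta>\lambda\ .
\end{equation}
Given $\vartheta\in(\pi/2,\pi)$, such a $\theta$ exists if $\sin\vartheta>\lambda$. When $\lambda=0$ we take $\theta=\vartheta/2$. The letters $c,C$ denote positive constants which may change from line to line. For given $\lambda$, they do not depend on the masses.

\subsection{The integrand}
Only three coordinates of each vertex will be deformed. The remaining dimensions, and the external mass, are absorbed into the function
$$W(w)=\int\frac{(\det\Lambda)^{3/2}}{(4\pi)^{3n/2}\,\Psi_G^{D/2}}
\exp\Big(M^2\EE(\mu)-K-\sum_e\frac{w_e}{4\alpha_e}\Big)\prod_e\alpha_e^{\nu_e-1}d\alpha_e\ .$$
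Each $\alpha_e$ runs along a ray with $|\arg\alpha_e|\leq\theta$ and $|\arg\alpha_e-\arg w_e|<\pi/2$. By lemma \ref{lemLaplace},
\begin{equation}\label{massdecay}
\Real\big(M^2\EE(\mu)-K\big)\leq-\Big(\cos\theta-\frac{\lambda^2}{\cos\theta}\Big)m^2\sum_e|\alpha_e|\ .
\end{equation}
The integrand thus decays exponentially at both ends of each ray, and the choice of rays is immaterial by Cauchy's theorem. Hence $W$ is holomorphic where all $w_e\neq0$ and $|\arg w_e|<\theta+\pi/2$.

If $|\arg w_e|\leq\vartheta$, choose $\arg\alpha_e=(\theta/\vartheta)\arg w_e$. The arguments of $\alpha_e$ and $\det\Lambda$ are bounded, so lemma \ref{lemLaplace} gives
\begin{equation}\label{Wbound}
|W(w)|\leq C\int_{\beta_e>0}\frac{\det\Lambda(\beta)^{3/2}}{\Psi_G(\beta)^{\Real D/2}}
\exp\Big(-c\sum_e\Big(m^2\beta_e+\frac{|w_e|}{\beta_e}\Big)\Big)\prod_e\beta_e^{\Real\nu_e-1}d\beta_e\ .
\end{equation}

\subsection{Admissible contours}
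Let $\Conf\cong\R^{3n}$ be the space of configurations $(\xi_v)$ of the vertices in $\R^3$, modulo translation. Write $\xi_e=\xi_{e^+}-\xi_{e^-}$. Since $G$ is connected, $R=\sum_e|\xi_e|$ is a norm on $\Conf$.

\begin{defn}
A \emph{contour} is a locally Lipschitz map $Z:\Conf\to\Conf\otimes\C$ whose derivative grows at most polynomially, and which satisfies $|Z_e|\leq CR$. It is \emph{admissible with gap} $g>0$ if, whenever $\xi_e\neq0$,
$$|Z_e^2|\geq g^2|\xi_e|^2\qquad\hbox{and}\qquad|\arg Z_e^2|\leq\vartheta\ .$$
An \emph{admissible homotopy} is a family of such contours with uniform constants, which is jointly locally Lipschitz with polynomially bounded derivative.
\end{defn}

Write $W(Z^2)$ for the value of $W$ at $w_e=Z_e^2$. The exponent of the product of the four plane waves is
$$\Theta_P(Z)=\sum_jk_j(P)\cdot Z_{v(j)}\ .$$

\begin{prop}\label{propContour}
There is a constant $c_0>0$ with the following properties.

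$(i)$. If $Z$ is admissible with gap $g$, then
$$\int_\Conf|W(Z^2)|\,e^{c_0mgR}\,d\xi\leq C\,g^{-3n}m^{-2\Real\omega}\ .$$

$(ii)$. Suppose also that $Z$ is admissibly homotopic to a real linear automorphism of $\Conf$. Then for small $P$ with $(P_1^2,P_2^2,P_3^2)=(S,U,T)$,
\begin{equation}\label{contourformula}
I_G=\pm\int_ZW(Z^2)\,e^{\Theta_P(Z)}\,dZ\ ,
\end{equation}
with a sign which does not depend on $P$.
\end{prop}
\begin{proof}
$(i)$. In $(\ref{Wbound})$ replace $|w_e|$ by $g^2|\xi_e|^2$. Apply $m^2\beta_e+g^2|\xi_e|^2/\beta_e\geq2mg|\xi_e|$ to one half of the exponent; this absorbs $e^{c_0mgR}$. The other half is a Gaussian in $\xi$, with integral $Cg^{-3n}\det\Lambda(\beta)^{-3/2}$. What remains is a convergent integral $(\ref{IG})$ with $Q=0$ and all masses equal to $cm$.

$(ii)$. Let $\eta>0$. If $|\arg w|\leq\vartheta$, then $w+\eta$ lies in the same sector, and $|w+\eta|\geq\sin\vartheta\,\max(|w|,\eta)$. The form $W(Z^2+\eta)e^{\Theta_P}dZ$ is holomorphic of top degree, hence closed, near the image of the homotopy. By $(\ref{Wbound})$ it decays exponentially in $R$ if $P$ is small, and how small does not depend on $\eta$. By Stokes' theorem, its integrals over the two ends of the homotopy agree. On the real end, the Gaussian integral
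$$\int_\Conf\exp\Big(\Theta_P(\xi)-\sum_e\frac{\xi_e^2}{4\alpha_e}\Big)d\xi=\frac{(4\pi)^{3n/2}}{(\det\Lambda)^{3/2}}\,e^{\EE(k(P))}$$
and $(\ref{split})$ give $(\ref{IG})$ with the extra factor $\exp(-\sum\eta/4\alpha_e)$. Now let $\eta\to0$. The majorant of $(i)$, with $g^2$ replaced by $g^2\sin\vartheta$, justifies the limit.
\end{proof}

\section{Height functions and slabs}\label{sectHeights}
No graphs appear in this section. Fix complex numbers $a,b$ with
$$\arg a=\delta\ ,\qquad\arg b=-\delta\ ,\qquad0<\delta<\pi/2\ ,\qquad|a|+|b|=1\ .$$
Constants may now depend on $a,b$, but not on the parameters $\varepsilon$ and $r$ below.

\subsection{A quadratic form}
Put $\varpi=ab/(a+b)$, so that $|\arg\varpi|<\delta$. Choose square roots, and consider the vector
\begin{equation}\label{embedding}
z=\Big(\sqrt a\,x,\ \ \sqrt b\,x',\ \ \frac{ad+bd'}{\sqrt{-a-b}}\Big)\in\C^3\ .
\end{equation}
We always write $y=d-d'$. Expanding the square gives
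\begin{equation}\label{form}
z^2=aA+bA'+\varpi y^2\ ,\qquad\hbox{where }\ A=x^2-d^2\ ,\quad A'=x'^2-d'^2\ .
\end{equation}
There is a \emph{mirror symmetry}: exchange $(x,d,a,\sigma_j)$ with $(x',d',b,\sigma'_j)$, change the sign of $y$, and take complex conjugates.

We use $\xi=(x,x',y)\in\R^3$ as coordinates, and prescribe $d$ as a function of $\xi$.

\begin{defn}
Let $0\leq\varepsilon\leq1$. An \emph{$\varepsilon$-height} is a function $\R^3\to\R$ such that, whenever two points differ by $(x,x',y)$, the difference $d$ of its values satisfies
\begin{equation}\label{height}
d\leq(1-\varepsilon)\max(|x|,\,|x'|+y)+\varepsilon\max(y,0)\ .
\end{equation}
\end{defn}

The $\varepsilon$-heights form a convex set containing $0$. If $f$ is a $0$-height, then $(1-\varepsilon)f$ and $(1-\varepsilon)f+\varepsilon y$ are $\varepsilon$-heights.

\begin{lem}\label{lemSector}
Let $(\xi,d)$ be the difference of two distinct points on the graph of an $\varepsilon$-height, with $\varepsilon>0$. Then
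\begin{equation}\label{sector}
|z^2|\geq c\,\varepsilon|\xi|^2\qquad\hbox{and}\qquad|\arg z^2|\leq\pi-\delta\ .
\end{equation}
\end{lem}
\begin{proof}
Put $E=|A|+|A'|+y^2$ and $H=\max(|x|,|x'|+y)$. Since $\max(y,0)\leq H$, we have $d\leq H$.

We first show that $\varepsilon|\xi|^2\leq51E$. After exchanging the two points we may assume $d\geq0$. If $d\leq4|y|$, then $d^2\leq16E$. Otherwise $(\ref{height})$ gives
$$H-d\geq\varepsilon(H-|y|)\geq\tfrac34\varepsilon d\ .$$
If $H=|x|$, it follows that $A\geq\varepsilon d^2$. If $H=|x'|+y$, then $|x'|-d'=H-d$ and $|x'|+d'\geq2d'\geq\frac32d$, so $A'\geq\varepsilon d^2$. In every case $\varepsilon d^2\leq16E$. The claim follows from $|\xi|^2\leq3E+3d^2$.

It remains to prove $|z^2|\geq cE$, and the bound on the argument. Suppose that $A\geq0$. As $e^{i\delta}b$ is real,
\begin{equation}\label{imag}
\Imag(e^{i\delta}z^2)=|a|\Imag(e^{2i\delta}A)+\Imag(e^{i\delta}\varpi)\,y^2\ .
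\end{equation}
This is at least $c(A+y^2)$. Hence $-\delta\leq\arg z^2\leq\pi-\delta$ and $A+y^2\leq C|z^2|$. By $(\ref{form})$, also $|A'|\leq C|z^2|$. The case $A'\geq0$ is the mirror image.

Suppose finally that $A=-\rho^2$ and $A'=-\rho'^2$, with $\rho,\rho'>0$. Then $|d|>|x|$ and $|d'|>|x'|$. If $d$ and $d'$ were both positive we would have $d>H$. Exchanging the points shows that they are not both negative either. Therefore $|y|=|d|+|d'|\geq\rho+\rho'$. Now use the identity
$$\frac{z^2}\varpi=\big(y^2-(\rho+\rho')^2\big)-\frac{(a\rho-b\rho')^2}{ab}\ .$$
The number $a\rho-b\rho'$ has argument in $[\delta,\pi-\delta]$ and modulus at least $c(\rho+\rho')$, and $ab>0$. So the right-hand side is the sum of a non-negative real number and a number in the sector $|\arg|\leq\pi-2\delta$ of modulus at least $c(\rho+\rho')^2$. It lies in that sector, and has modulus at least $cy^2\geq cE/2$. We conclude using $|\arg\varpi|<\delta$.
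\end{proof}

\subsection{The folded height}
Let $\med$ denote the median of three real numbers. For $r\geq0$, put
$$\varphi_r(x)=\med(-r,x,r)\ ,\qquad\ell=\max(|x|-r,0)\ ,$$
so that $x-\varphi_r(x)=\sgn(x)\ell$. Define
\begin{equation}\label{fold}
d_r(x,x',y)=\med\big(-\ell,\ y+\sgn(x)x',\ \ell\big)\ .
\end{equation}
This function is Lipschitz in $(r,\xi)$, and vanishes on the \emph{slab} $|x|\leq r$.

\begin{lem}\label{lemFold}
The function $d_r$ and its mirror image $y+d_r(x',x,-y)$ are $0$-heights.
\end{lem}
\begin{proof}
Take two points $\xi_1,\xi_2$, and let $\Delta$ denote the value at the first minus the value at the second. Suppose that they lie outside the slab on the same side. The increment of a median is at most the largest increment of its entries, so $\Delta d_r\leq\max(|\Delta x|,|\Delta x'|+\Delta y)$. In all other cases $|\Delta d_r|\leq\ell_1+\ell_2\leq|\Delta x|$. For the mirror image, note that $y+\max(|x'|,|x|-y)=\max(|x|,|x'|+y)$.
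\end{proof}

\subsection{Rotating the slab}
Let $\gamma_\varepsilon=(1-\varepsilon)(\pi/2-\delta)$. For $0\leq\gamma\leq\gamma_\varepsilon$, define a map $z_{r,\varepsilon,\gamma}:\R^3\to\C^3$ by substituting
\begin{equation}\label{slab}
x\ \mapsto\ x+(e^{i\gamma}-1)\varphi_r(x)\ ,\qquad d=(1-\varepsilon)d_r(\xi)\ ,\qquad d'=d-y
\end{equation}
in $(\ref{embedding})$. Its mirror image rotates the slab $|x'|\leq r$ by $e^{-i\gamma}$.

\begin{lem}\label{lemSlab}
For $\varepsilon>0$, the estimates $(\ref{sector})$ hold for the difference of the values of $z_{r,\varepsilon,\gamma}$ at any two distinct points.
\end{lem}
\begin{proof}
If $\Delta\varphi_r=0$, this is lemma \ref{lemSector}. Otherwise order the points so that $\varphi=\Delta\varphi_r>0$. Then $x_1>-r$ and $x_2<r$, so $\Delta(x-\varphi_r)=\ell_1+\ell_2$. Call this number $l$. The difference $(x,x',y,d)$ satisfies $x=l+\varphi$ and $|d|\leq(1-\varepsilon)l$. Formulae $(\ref{form})$ and $(\ref{imag})$ hold with
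$$A=(l^2-d^2)+2l\varphi\,e^{i\gamma}+\varphi^2e^{2i\gamma}\ .$$
The angles $2\delta+\gamma$ and $2\delta+2\gamma$ lie between $2\delta$ and $\pi-\varepsilon(\pi-2\delta)$. By concavity, their sines are at least $\varepsilon\sin2\delta$. Also $l^2-d^2\geq\varepsilon l^2$. Therefore
$$\Imag(e^{i\delta}z^2)\geq c\,\varepsilon(x^2+y^2)\ .$$
This bounds the argument, and gives $\varepsilon(x^2+y^2)\leq C|z^2|$. Since $|A|\leq x^2$, formula $(\ref{form})$ gives $\varepsilon|A'|\leq C|z^2|$. Finally $x'^2\leq|A'|+2x^2+2y^2$.
\end{proof}

\subsection{Plane waves}
Let $P^0=(\sqrt a,\sqrt b,\sqrt{-a-b})$. For the vector $(\ref{embedding})$,
\begin{equation}\label{wave}
2k_j(P^0)\cdot z=a(\sigma_jx-\sigma_j\sigma'_jd)+b(\sigma'_jx'-\sigma_j\sigma'_jd')\ .
\end{equation}
The difference of the two brackets is the linear form
$$L_j(\xi)=\sigma_jx-\sigma'_jx'-\sigma_j\sigma'_jy\ .$$
The mirror symmetry changes its sign. The next lemma is the reason for the choice $(\ref{fold})$.

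\begin{lem}\label{lemWave}
If $L_j(\xi)=r$, then $\Real\big(k_j(P^0)\cdot z_{r,0,\gamma_0}(\xi)\big)\leq0$.
\end{lem}
\begin{proof}
Drop the index $j$, and put $B=\sigma(x-\varphi_r)-\sigma\sigma'd_r$. Since $L(\xi)=r$, the expression $(\ref{wave})$ becomes
$$aB+b\,(B+\sigma\varphi_r-r)+ae^{i\gamma_0}\sigma\varphi_r\ .$$
The last term is imaginary, $\sigma\varphi_r\leq r$, and $a,b$ have positive real parts. So it suffices to show that $B\leq0$. If $\sigma x\leq r$, then $\sigma(x-\varphi_r)=-\ell$, and $B\leq0$ because $|d_r|\leq\ell$. If $\sigma x>r$, then $\sgn x=\sigma$, and the equation $L(\xi)=r$ reads $y+\sigma x'=\sigma\sigma'\ell$. Hence $d_r=\sigma\sigma'\ell$ and $B=0$.
\end{proof}

\begin{example}
Take $r=\varepsilon=0$ and $\xi=(\sigma_j,\sigma'_j,0)$. Then $d=d'=\sigma_j\sigma'_j$ and $z=2k_j(P^0)$. The image of $z_{0,0,\gamma_0}$ is therefore a cone containing the four external null rays. In particular, the factor $\varepsilon$ cannot be dropped from $(\ref{sector})$.
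\end{example}

\section{Continuation to complex scattering angles}\label{sectContinuation}

\subsection{Normalisation}
Let $(S,U)\in\Omega_\lambda$. If $S,T,U$ lie on a line through $0$, lemma \ref{lemReal} applies. Otherwise, as their sum is zero, they divide the plane into three sectors of angle less than $\pi$. One of these contains the positive axis. After relabelling the legs, and rescaling the masses and momenta together, we can write
$$S=e^{i\kappa}a\ ,\qquad U=e^{i\kappa}b\ ,\qquad|\kappa|<\delta\ ,$$
with $a,b$ as in \S\ref{sectHeights}. Put $P=e^{i\kappa/2}P^0$ and
$$\vartheta=\pi-\delta+|\kappa|=\pi-\min(\arg S,-\arg U)\ .$$
Then $\vartheta>\pi/2$ and $\sin\vartheta>\lambda$, so we can choose $\theta$ as in $(\ref{angles})$.

\subsection{The contour}
The map $(L_1,\ldots,L_4)$ is an isomorphism from $\R^3$ onto the vectors in $\R^4$ with sum zero. Each configuration in $\Conf$ therefore has a unique representative for which
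$$L_1(\xi_{v(1)})=L_2(\xi_{v(2)})=L_3(\xi_{v(3)})=L_4(\xi_{v(4)})\ .$$
Call the common value $\tau$. The representative depends linearly on the configuration, so $|\xi_v|\leq CR$. Put
$$r=\max(|\tau|-1,0)\ ,\qquad\chi=\med\big(0,\tfrac{1+\tau}2,1\big)\ .$$

\begin{defn}
Let $0<\varepsilon\leq1$. For each vertex $v$, with $\xi_v=(x,x',y)$, let $Z^\varepsilon_v$ be $e^{-i\kappa/2}$ times the vector $(\ref{embedding})$, where
$$d=\chi\,(1-\varepsilon)d_r(x,x',y)+(1-\chi)\big(y+(1-\varepsilon)d_r(x',x,-y)\big)\ ,\qquad d'=d-y\ .$$
If $\tau\geq1$, the slab $|x|\leq r$ is rotated by $e^{i\gamma_\varepsilon}$ as in $(\ref{slab})$. If $\tau\leq-1$, the slab $|x'|\leq r$ is rotated by $e^{-i\gamma_\varepsilon}$.
\end{defn}

In a given configuration, all vertices are moved by the same map $\R^3\to\C^3$. Up to the factor $e^{-i\kappa/2}$, this map is $z_{r,\varepsilon,\gamma_\varepsilon}$ for $\tau\geq1$, and its mirror image for $\tau\leq-1$. For $|\tau|\leq1$ we have $r=0$, and it interpolates between the two. The map $Z^\varepsilon$ is locally Lipschitz, with derivative at most $C(1+R)$.

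\begin{prop}\label{propMain}
$(i)$. The contour $Z^\varepsilon$ is admissible with gap $c\sqrt\varepsilon$.

$(ii)$. It is admissibly homotopic to a real linear automorphism of $\Conf$.

$(iii)$. We have $\Real\Theta_P(Z^\varepsilon)\leq C_1(1+\varepsilon R)$, where $C_1$ depends only on $G$.
\end{prop}
\begin{proof}
$(i)$. For fixed $\tau$, the function $d$ is an $\varepsilon$-height, by lemma \ref{lemFold} and convexity. Apply lemma \ref{lemSector} if $|\tau|\leq1$, and lemma \ref{lemSlab} or its mirror image otherwise. The factor $e^{-i\kappa/2}$ changes the argument of a square by $-\kappa$, which gives the bound $\vartheta$.

$(ii)$. First decrease the angle of the slab from $\gamma_\varepsilon$ to $0$, which lemma \ref{lemSlab} allows. Next shrink $d$ linearly to $0$ through $\varepsilon$-heights, keeping $d'=d-y$. We arrive at a diagonal linear map in $(x,x',y)$. The squares of its entries are $e^{-i\kappa}$ times $a$, $b$ and $-b^2/(a+b)$. The arguments of these three numbers lie in $[-\delta,\pi-\delta)$. So the squared entries lie in a sector of angle less than $\pi$, contained in $|\arg|\leq\vartheta$. This remains true if we shrink their arguments linearly to $0$. At the end all three entries are real.

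$(iii)$. The phases $e^{\pm i\kappa/2}$ cancel in $\Theta_P$. By $(\ref{wave})$ and $|a|,|b|\leq1$, replacing $\varepsilon$ by $0$ changes $\Theta_P$ by at most $C\varepsilon R$, with $C$ depending only on $G$. So let $\varepsilon=0$.

If $\tau\geq-1$, then $|\tau-r|\leq1$, and $\xi_{v(j)}$ is within distance $1$ of the plane $L_j=r$. The function in lemma \ref{lemWave} is Lipschitz in $\xi$ with an absolute constant, so at $\xi_{v(j)}$ it is bounded above by an absolute constant. If $\tau\leq1$, the same holds for its mirror image. Finally, $k_j(P)\cdot Z^0_{v(j)}$ is the convex combination of these two expressions with weights $\chi$ and $1-\chi$.
\end{proof}

\subsection{Proof of theorem \ref{thmC}}
The argument also applies to any $G$ when $M=0$. Let $g=c\sqrt\varepsilon$ be the gap of $Z^\varepsilon$. Choose
\begin{equation}\label{eps}
\varepsilon=\min(1,c'm^2)\ ,
\end{equation}
with $c'$ so small that $C_1\varepsilon\leq\frac13c_0mg$. By proposition \ref{propMain} $(iii)$,
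$$\Real\Theta_{P'}(Z^\varepsilon)\leq C_1+\tfrac23c_0mgR$$
for all $P'$ in a small convex neighbourhood of the segment from $0$ to $P$. The Jacobian of $Z^\varepsilon$ is at most
$$C(1+R)^{3n}\leq C\big(1+(mg)^{-1}\big)^{3n}e^{c_0mgR/3}\ .$$
By proposition \ref{propContour} $(i)$, the right-hand side of $(\ref{contourformula})$ converges uniformly on this neighbourhood. It defines a holomorphic function $F(P')$.

For $(S',U')$ near $(S,U)$, let $P'$ be the triple of square roots of $(S',U',T')$ which is near $P$. By proposition \ref{propContour} $(ii)$, we have $F(\sqrt\rho\,P')=I_G(\rho S',\rho U')$ for small $\rho$. The left-hand side continues this germ along $0<\rho\leq1$, holomorphically in $(S',U')$. Hence every point of $\Omega_\lambda$ is regular. \qed

\subsection{A bound}
Let $M=0$, and consider the real homogeneous polynomial
$$\Pi=\Imag s\cdot\Imag t\cdot\Imag u\cdot\Imag(s\bar u)\ .$$

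\begin{lem}\label{lemBound}
There are $C,N$, depending only on $G$ and the compact set of $(D,\nu)$, such that wherever $\Pi\neq0$,
$$|I_G|\leq C\,(m+m^{-1})^N(1+|s|+|t|)^N\,|\Pi|^{-N}\ .$$
\end{lem}
\begin{proof}
First let $|s|+|u|=1$, and put $\varrho=|\Pi|$. Each factor of $\Pi$ has modulus between $\varrho$ and $1$. Therefore $|a|$, $|b|$, $|a+b|$, $\sin\delta$, $\sin2\delta$, $\sin\vartheta$ and $\cos\theta=\cos(\vartheta-\theta)$ are at least $\varrho/2$. Moreover
$$\Imag(e^{i\delta}\varpi)=|b|\Imag(a\bar b)/|a+b|^2\geq\varrho^2\ ,$$
and likewise for its mirror image.

The constants in $(\ref{Wbound})$, in $(\ref{sector})$, in proposition \ref{propContour} $(i)$ and in the Jacobian depend on $(s,t)$ only through bounded powers of these quantities. The one constant which is exponentiated is $C_1$, and it does not depend on $(s,t)$. With $(\ref{eps})$, this bounds $|F(P)|$ by a constant times a power of $(m+m^{-1})/\varrho$.

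In general, multiplying $s,t$ and all $m_e^2$ by $\rho>0$ multiplies $I_G$ by $\rho^{-\omega}$. This introduces bounded powers of $|s|+|u|$. They are absorbed by enlarging $N$, since $|\Pi|\leq(|s|+|u|)^5$, provided that the exponent of $1+|s|+|t|$ is taken sufficiently large compared with that of $|\Pi|$. As with $C$, we allow the different occurrences of $N$ to denote different exponents.
\end{proof}

\section{The double dispersion relation}\label{sectDispersion}
Throughout this section $M=0$. We know that $I_G$ is holomorphic on $\Omega_0$, and we now complete the proof of theorem \ref{thmA}.

\subsection{Thresholds}
Let $\mathcal T$ be the interior of the set where $(\ref{IG})$ converges absolutely. It is convex, contains $0$, and is invariant under imaginary translations. On $\mathcal T$ the radial continuation is given by $(\ref{IG})$.

\begin{lem}\label{lemForward}
The tube $\mathcal T$ contains the points $(s,t)=(s,0)$ with $0\leq s<s_0$.
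\end{lem}
\begin{proof}
Regard the $\alpha_e$ as resistances, and let $\phi$ be the potential of a unit current from $v(1)$ to $v(4)$. Write $\phi_j$ for its value at $v(j)$. At $t=0$, formula $(\ref{split})$ gives $Q=s(\phi_2-\phi_3)$. It suffices to prove that $s_0(\phi_2-\phi_3)\leq K$.

We may assume that $\phi_2>\phi_3$. By the maximum principle, $\phi_1\geq\phi_2$ and $\phi_3\geq\phi_4$. For almost every level between $\phi_3$ and $\phi_2$, the edges crossing it form a cut separating legs $1,2$ from legs $3,4$. Their currents $f_e>0$ sum to $1$. By the Cauchy--Schwarz inequality, the sum of $m_e^2/f_e$ over the cut is at least $s_0$. Integrate over the levels, noting that $e$ crosses an interval of levels of length $\alpha_ef_e$.
\end{proof}

\begin{prop}
The function $I_G$ extends holomorphically to $\Omega$.
\end{prop}
\begin{proof}
Fix $s_1\in[0,s_0)$. Let $V$ be a connected open set containing $i$, relatively compact in the upper half $t$-plane. For small $\eta>0$, the function $I_G$ is holomorphic on $\{|s-s_1-i\eta|<\eta\}\times V$. Let $\rho(t)\geq\eta$ be the Hartogs radius of its expansion in powers of $s-s_1-i\eta$. By Hartogs' theorem, $-\log\rho$ is subharmonic.

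Since $(s_1,i)\in\mathcal T$, we have $\rho(i)>\eta$. By the maximum principle, $\rho>\eta$ on all of $V$. Hence $I_G$ extends from $\Imag s>0$ to a neighbourhood of $\{s_1\}\times V$. It extends from $\Imag s<0$ in the same way. The two extensions agree near $(s_1,i)$, and so along all of $\{s_1\}\times V$.

Repeating this for the lower half-plane, and for the other two channels, extends $I_G$ to $\Omega\setminus\R^2$. A totally real plane in $\C^2$ is a removable singularity for holomorphic functions.
\end{proof}

\subsection{Polynomial growth}
For $\mathbf x=(s,t)\in\Omega$, let $2\rho(\mathbf x)$ be the smaller of $1$ and the distance from $\mathbf x$ to the boundary of $\Omega$.

\begin{prop}\label{propGrowth}
On $\Omega$ we have $|I_G|\leq C\,(m+m^{-1})^N(1+|s|+|t|)^N\rho^{-N}$.
\end{prop}
\begin{proof}
The subharmonic function $\log|I_G|$ is bounded at $\mathbf x$ by its mean over the ball of radius $\rho$. By lemma \ref{lemBound}, it suffices to bound the mean of $\log|\Pi|$ from below by $5\log\rho-C$. For polynomials of bounded degree, the mean of the logarithm of the modulus over the unit ball is at least the logarithm of the largest coefficient, minus a constant. Apply this to $\mathbf y\mapsto\Pi(\mathbf x+\rho\mathbf y)$, whose part of top degree is $\rho^5\Pi(\mathbf y)$.
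\end{proof}

\subsection{The representation}
Let $\Gamma_s$ be the boundary of a thin neighbourhood of $[s_0,\infty)$ of constant width, oriented clockwise. Define $\Gamma_t$ and $\Gamma_u$ similarly. For a large integer $N$, put
$$f=I_G\big/\big((s-s_0)(t-t_0)(u-u_0)\big)^N\ .$$

\begin{cor}
For $(s,t)\in\Omega$, and contours close enough to the cuts,
\begin{multline}\label{Mandelstam}
(2\pi i)^2f(s,t)=\int_{\Gamma_s\times\Gamma_t}\frac{f\,ds'\,dt'}{(s'-s)(t'-t)}
+\int_{\Gamma_s\times\Gamma_u}\frac{f\,ds'\,du'}{(s'-s)(u'-u)}\\
+\int_{\Gamma_t\times\Gamma_u}\frac{f\,dt'\,du'}{(t'-t)(u'-u)}\ ,
\end{multline}
where $f$ is evaluated on $s'+t'+u'=0$ in each integral.
\end{cor}
\begin{proof}
By proposition \ref{propGrowth}, at a fixed distance from the cuts $f$ decays like a high negative power of $|s|+|t|$. Let $(s,t)$ be small, and apply Cauchy's formula at fixed $t$. This gives two integrals, over $s'\in\Gamma_s$ and $u'\in\Gamma_u$. For fixed $s'$ or $u'$ the real part of that variable is positive, so the two cuts in the $t$-plane are far apart. Apply Cauchy's formula again in this plane.

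We obtain the first and third terms of $(\ref{Mandelstam})$, and two integrals over $\Gamma_s\times\Gamma_u$. Their kernels add up to
$$\frac1{s'+u'+t}\Big(\frac1{s'-s}+\frac1{u'-u}\Big)=\frac1{(s'-s)(u'-u)}\ .$$
The general case follows by continuation along the segment from $0$ to $(s,t)$.
\end{proof}

This is the subtracted Mandelstam representation, with the three double spectral distributions written as contour integrals. Theorem \ref{thmA} is proved.

\section{Massless internal lines}\label{sectMassless}
Now let $M=0$ and $m_e\geq0$. Let $I_\eta$ be the integral with squared masses $m_e^2+\eta$, and consider its Mellin transform
$$J(\zeta,D,\nu;s,t)=\int_0^1\eta^{\zeta-1}I_\eta\,d\eta\ .$$
By proposition \ref{propGrowth}, $|I_\eta|\leq C\eta^{-N}$ locally uniformly on $\Omega_0$, with a fixed $N$. Hence $J$ is holomorphic on $\mathcal V\times\Omega_0$, where $\mathcal V$ is a small ball on which $(D,\nu)$ is convergent and $\Real\zeta$ is large.

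A \emph{gamma factor} will mean a finite product $\prod\Gamma(l_i)$, where the $l_i$ are non-constant affine-linear functions of $(\zeta,D,\nu)$ with rational coefficients.

\begin{lem}\label{lemPointwise}
For each $(s,t)\in\Omega_0\cap i\R^2$, the function $J$ is the product of a gamma factor and an entire function of $(\zeta,D,\nu)$.
\end{lem}
\begin{proof}
At such a point $Q$ is imaginary and $(\ref{IG})$ converges. Integrating out the overall scale gives
\begin{equation}\label{projective}
I_\eta=\Gamma(\omega)\int_{\sum\alpha_e=1}\Psi_G^{\omega-D/2}\,(F_1-iF_2)^{-\omega}\prod_e\alpha_e^{\nu_e-1}\,d\alpha\ ,
\end{equation}
where $F_1=(\eta+K)\Psi_G\geq0$ and $F_2=\Phi_G/i$ are real polynomials.

We argue as in \cite{At}. By Hironaka's theorem, after a proper real analytic modification the functions $\eta$, $1-\eta$, $\alpha_e$, $\Psi_G$ and $F_1^2+F_2^2$ are locally monomials times units. The last monomial is a square $x^{2k}$. The quotients $F_1/x^k$ and $F_2/x^k$ are bounded, hence analytic, and have no common zero.

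A partition of unity now writes $J/\Gamma(\omega)$ as a finite sum of integrals of $\prod x_i^{l_i-1}$, over an orthant, against smooth compactly supported functions which are entire in the parameters. Each such integral is $\prod\Gamma(l_i)$ times an entire function.
\end{proof}

\begin{prop}\label{propMellin}
There is a gamma factor $\Gamma_*$ such that $J/\Gamma_*$ extends holomorphically to all $(\zeta,D,\nu)$ and all $(s,t)\in\Omega_0$.
\end{prop}
\begin{proof}
There are countably many gamma factors, and an open subset of $i\R^2$ is not pluripolar. So a single $\Gamma_*$ works in lemma \ref{lemPointwise} on a non-pluripolar set $\mathcal S$.

Let $c_k(s,t)$ be the Taylor coefficients of $J/\Gamma_*$ at the centre of $\mathcal V$. The plurisubharmonic functions $\psi_k=|k|^{-1}\log|c_k|$ are locally uniformly bounded above on the connected set $\Omega_0$, and tend to $-\infty$ on $\mathcal S$. We claim that they tend to $-\infty$ locally uniformly on $\Omega_0$.

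If not, a subsequence converges in $L^1_{\mathrm{loc}}$ to a plurisubharmonic function $\psi\not\equiv-\infty$, which is the upper regularisation of its upper limit \cite[\S3.2]{Ho}. By the theorem of Bedford and Taylor on negligible sets \cite{BT}, $\psi$ equals this upper limit outside a pluripolar set. Then $\mathcal S$ is pluripolar, a contradiction. So the Taylor series converges for all $(\zeta,D,\nu)$, locally uniformly on $\Omega_0$.
\end{proof}

\begin{defn}
The \emph{regularised integral} $I_G$ is the residue of $J$ at $\zeta=0$, taken for generic $(D,\nu)$.
\end{defn}

This is the usual rule of retaining the term of order $\eta^0$. In particular, if $(\ref{projective})$ converges and has a limit as $\eta\to0$ on an open set of $(D,\nu)$, then the residue is that limit.

By proposition \ref{propMellin}, the residue is a finite sum of functions holomorphic in $(D,\nu)$ and in $(s,t)\in\Omega_0$, multiplied by Laurent coefficients of $\Gamma_*$. The latter do not depend on $(s,t)$, and have their poles on hyperplanes. This proves theorem \ref{thmB}.

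\section{Amplitudes and open problems}\label{sectFinal}

\subsection{Numerators}
A Feynman integral with a polynomial numerator is a finite sum of scalar integrals $(\ref{IG})$ with shifted $D$ and $\nu$, multiplied by tensors polynomial in the external momenta \cite{Ta}. Our theorems therefore apply to the coefficient functions of amplitudes with spin. For example, in Feynman gauge the regularised four-photon and four-gluon amplitudes are holomorphic on $\Omega_0$ at every order of perturbation theory, for any masses of the charged fields.

\subsection{Further questions}
\begin{enumerate}
\item Can the wedges in theorem \ref{thmC} be removed when $M\leq m$? They enter our proof only through the estimate $(\ref{massdecay})$, which requires $\cos\theta>\lambda$. Removing them seems to need a contour adapted to massive external lines.
\item The number of subtractions that we obtain depends on the graph. It would be useful to know the least possible number.
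\item For five or more massless particles the height function would have to take values in a space of higher dimension. We do not know the analogue of $(\ref{fold})$.
\end{enumerate}

\end{document}
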